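# Global existence and partial regularity for the stochastic harmonic map flow and the stochastic Landau–Lifshitz–Gilbert equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak martingale solutions of the harmonic map heat flow with tangential Stratonovich noise, for arbitrary closed domain and target manifolds. Almost surely they are smooth in space outside a closed set of parabolic codimension at least two. In dimensions at most four we allow a gyromagnetic term. In particular, the three-dimensional stochastic Landau–Lifshitz–Gilbert equation has global partially regular solutions.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d\ge2$. Let $N\subset\mathbb R^L$ be a smooth compact submanifold without boundary, with nearest-point projection $\pi$. The tension field of $u\in H^1(M;N)$ is the distribution
$$\tau(u)=\Delta u-D^2\pi(u)(\nabla u,\nabla u).$$
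Let $J(p)$ be a skew-symmetric endomorphism of $T_pN$, smooth in $p$. Let $V_k(x,p)\in T_pN$, $k\ge0$, be smooth, with
$$\sum_k\|V_k\|_{C^m(M\times N)}^2<\infty\quad\text{for every }m.$$
With $W^0_t=t$ and independent Brownian motions $W^1,W^2,\dots$, we study
$$\mathrm du=(I+J(u))\,\tau(u)\,\mathrm dt+\sum_{k\ge0}V_k(x,u)\circ \mathrm dW^k,\qquad u(0)=u_0. \tag{1.1}$$
For $J=0$ this is the stochastic harmonic map flow. For $N=S^2$, $J(p)=\lambda\,p\times\cdot$ and $V_k=p\times h_k(x)$, it is the stochastic Landau–Lifshitz–Gilbert (LLG) equation.

A *weak martingale solution* consists of a filtered probability space, Brownian motions $W^k$, and an adapted process $u$ with the following properties. Almost surely $u\in C([0,\infty);L^2)$, $u$ is locally bounded in $H^1(M;N)$, $\tau(u)\in L^2_{loc}([0,\infty);L^2)$, and
$$u(t)=u_0+\int_0^t(I+J(u))\tau(u)\,\mathrm ds+X_t,$$
where
$$X_t=\int_0^t\Big(V_0+\tfrac12\sum_{k\ge1}(DV_k)V_k\Big)(\cdot,u)\,\mathrm ds+\sum_{k\ge1}\int_0^tV_k(\cdot,u)\,\mathrm dW^k. \tag{1.2}$$
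Throughout, $D$ differentiates in the target variable.

### Known results

Without noise, Chen and Struwe [4] constructed global partially regular solutions for $J=0$ and all $M,N$, using Struwe's monotonicity formula [19]. Cheng [5] estimated the singular set at each time. For the LLG equation, partially regular solutions are due to Melcher [15] for $d=3$ and to Wang [21] for $d\le4$.

With noise, the best results I know are the following.

- **General targets** have been treated on one-dimensional domains, by Funaki [9] and, for space-time white noise, by Bruned, Gabriel, Hairer and Zambotti [1].
- **For $N=S^2$ and $d=2$**, Struwe-type solutions were constructed by Hocquet [12] for $J=0$, and by Goldys, Jiao and Melcher [11] for the LLG equation.
- **For $N=S^2$ and $d=3$**, Brzeźniak, Goldys and Jegaraj [3] constructed weak martingale solutions, using the symmetry of the sphere. Lasarzik, Metzger and Reiter [14] recently constructed probabilistically strong energy-variational solutions for $J=0$, which satisfy $|u|\le1$. Neither result gives partial regularity.

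The partial regularity theorem of Du and Wang [7] concerns a different system, of Ericksen–Leslie type.

### The new result

Let $\mathcal P^d$ be the $d$-dimensional Hausdorff measure for the metric $\operatorname{dist}(x,x')+|t-t'|^{1/2}$. In this metric space-time has dimension $d+2$.

**Theorem.** *Assume either*

*(A) $J=0$, with $d\ge2$ arbitrary, or*

*(B) $2\le d\le4$, with $J$ arbitrary.*

*For every $u_0\in H^1(M;N)$, equation (1.1) has a global weak martingale solution $u$. There are random variables $\Lambda_T$, $T\in\mathbb N$, satisfying $\mathbb E\Lambda_T^p\le C_{p,T}(1+\|\nabla u_0\|_{L^2}^2)^p$ for all $1\le p<\infty$, such that almost surely:*

1. *$\sup_{t\le T}\frac12\|\nabla u(t)\|_{L^2}^2+\int_0^T\|\tau(u)\|_{L^2}^2\,\mathrm dt\le\Lambda_T$.*
2. *Outside a relatively closed set $\Sigma\subset M\times(0,\infty)$, all spatial derivatives of $u$ exist and are continuous in $(x,t)$.*
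3. *With $\Sigma_t=\{x:(x,t)\in\Sigma\}$,*
$$\mathcal P^d\big(\Sigma\cap\{t<T\}\big)\le CT\Lambda_T,\qquad \mathcal H^{d-2}(\Sigma_t)\le C\Lambda_T\quad\text{for every }t\in(0,T).$$

*The constant $C$ depends only on $M,N,J,(V_k)$.*

For example, the stochastic LLG equation on $\mathbb T^3$ has a global solution whose singular set has finite length at every positive time.

To my knowledge, existence for general targets is new in every dimension $d\ge2$, and partial regularity for $d\ge3$ is new even for $S^2$. The dimension ranges and the codimension match the deterministic theorems above. The fields $V_k$ need not commute or generate isometries. We do not treat boundaries or spatially rough noise, and we do not claim uniqueness.

### Method

We start from the compatibility principle of Panda [17]. If penalty and noise are chosen so that the noise is exactly orthogonal to the penalty force, then the stochastic part of the energy law contains no negative power of the penalty parameter. In [17] this principle determines a numerical scheme for nematic liquid crystals at fixed penalty. A related scheme for the penalised sphere-valued flow appears in [16].

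We impose this orthogonality for a general target. It is a pointwise identity, so it survives multiplication by any weight, including a backward heat kernel. The main new step is Proposition 3.1. It converts the resulting Itô formulas into a local energy inequality and a monotonicity formula that hold pathwise, at all centres and all small scales simultaneously, and uniformly in the penalty.

The remaining argument is pathwise. It uses good and bad time slices as in [8, 15, 21], Hedberg's maximal function argument, and a Doss–Sussmann change of variables.

**Notation.** For $z=(x,t)$, put
$$P_r(z)=B_r(x)\times(t-r^2,t),\qquad Q_r(z)=B_r(x)\times(t-r^2,t+r^2).$$
Fix $r_M\le1/10$ so small that on balls of radius $4r_M$ the metric in normal coordinates is close to the Euclidean one. Constants $c,C$ are deterministic and depend only on $M,N,J,(V_k)$, unless stated otherwise.

## 2. A compatible penalisation

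Choose $\delta_0>0$ such that $\pi$ is smooth on the $4\delta_0$-neighbourhood of $N$. Let $\beta$ be a smooth cutoff supported there and equal to $1$ on the $3\delta_0$-neighbourhood. Put $F(y)=\chi(\operatorname{dist}(y,N)^2)$, where $\chi$ is smooth and nondecreasing, $\chi(s)=s/2$ for $s\le\delta_0^2$, and $\chi$ is constant for $s\ge4\delta_0^2$. Extend the data to $\mathbb R^L$ by
$$\Pi=\beta\pi,\qquad V_k(x,y)=\beta(y)V_k(x,\pi y),\qquad J(y)=\beta(y)J(\pi y)D\pi(\pi y).$$
For $p\in N$, the matrix $D\pi(p)$ is the orthogonal projection onto $T_pN$. Thus $J(y)$ is skew. Wherever $DF(y)\neq0$, it is a multiple of the normal vector $y-\pi y$. This gives the **compatibility identities**
$$DF\cdot V_k=0,\qquad D\Pi\,DF=0\qquad\text{on }\mathbb R^L. \tag{2.1}$$
We also have
$$D^2F\ge-C(|DF|+F)I,\qquad F\le C(|DF|^2+F^2). \tag{2.2}$$
Indeed, within distance $\delta_0$ of $N$ we have $|DF|=\operatorname{dist}(\cdot,N)$, and $D^2F\ge0$ on $N$. Elsewhere $F\ge\delta_0^2/2$.

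For smooth $u:M\to\mathbb R^L$ and $0<\varepsilon\le1$, write
$$e=\tfrac12|\nabla u|^2+\varepsilon^{-2}F(u),\qquad E=\int_Me,\qquad f=\varepsilon^{-2}DF(u),\qquad\tau_\varepsilon=\Delta u-f.$$
The stress tensor $S_{ij}=e\,g_{ij}-\partial_iu\cdot\partial_ju$ satisfies
$$\operatorname{div}S=-\tau_\varepsilon\cdot\nabla u. \tag{2.3}$$

Choose smooth $u_0^\varepsilon:M\to\mathbb R^L$ with $\|u_0^\varepsilon-u_0\|_{H^1}\le\varepsilon^2$. Since $F(u_0^\varepsilon)\le C|u_0^\varepsilon-u_0|^2$, its energy is at most $C(1+\|\nabla u_0\|_{L^2}^2)$. We solve
$$\mathrm du^\varepsilon=A_\varepsilon\tau_\varepsilon\,\mathrm dt+\sum_{k\ge0}V_k(x,u^\varepsilon)\circ\mathrm dW^k,\qquad A_\varepsilon=I+J(\bar u^\varepsilon),\qquad u^\varepsilon(0)=u_0^\varepsilon. \tag{2.4}$$
To define $\bar u^\varepsilon$, fix a sequence of smooth maps that is dense in $L^2(M;\mathbb R^L)$. On $[j\varepsilon,(j+1)\varepsilon)$, let $\bar u^\varepsilon$ be its first member within $L^2$-distance $\varepsilon$ of $u^\varepsilon(j\varepsilon)$.

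Equation (2.4) has a global solution with paths in $C([0,\infty);C^m(M))$ for every $m$. To see this, work on one time step and on one of the countably many events on which $\bar u^\varepsilon$ is fixed. There $A_\varepsilon\Delta$ is a deterministic strongly elliptic operator with smooth coefficients. It generates an analytic semigroup on $W^{m,p}$, for $m\ge1$ and $p>d$.

The other terms are superposition operators of smooth functions with compact support in $y$. They are Lipschitz on bounded subsets of $W^{m,p}$ and are bounded by $C'(1+\|u\|_{W^{m,p}})$. Here $C'$ is independent of $u$ if $m=1$. For general $m$ it depends on $u$ only through $\|u\|_\infty$, by Moser's inequality. Semilinear equations with locally Lipschitz coefficients have unique maximal solutions, and linear growth excludes explosion [2, 20]. Apply this first with $m=1$, and then for every $m$, stopping when $\|u\|_\infty$ becomes large.

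Until Section 5, $u$ denotes $u^\varepsilon$ unless stated otherwise.

**Lemma 2.1 (weighted energy law).** *For smooth deterministic $\psi(x,t)\ge0$,*
$$\mathrm d\int\psi e=\big(\mathcal D(\psi)+R(\psi)\big)\mathrm dt+\sum_{k\ge1}H_k(\psi)\,\mathrm dW^k,$$
$$\mathcal D(\psi)=\int\big(e\,\partial_t\psi-\psi|\tau_\varepsilon|^2-A_\varepsilon\tau_\varepsilon\cdot\nabla_{\nabla\psi}u\big).$$
*The functionals $R$ and $H_k$ are linear in $\psi$ and satisfy*
$$|R(\psi)|+\|(H_k(\psi))_k\|_{\ell^2}\le C\int|\psi|(1+e), \tag{2.5}$$
*with $C$ independent of $\varepsilon$.*

*Proof.* The term $\mathcal D$ results from integration by parts and the identity $A_\varepsilon\tau_\varepsilon\cdot\tau_\varepsilon=|\tau_\varepsilon|^2$.

The penalty contributes nothing to $R$ or $H_k$. Indeed $DF\cdot V_k=0$, and differentiating this along $V_k$ gives $D^2F(V_k,V_k)+DF\cdot(DV_k)V_k=0$. Hence
$$H_k(\psi)=\int\psi\,\nabla u\cdot\nabla[V_k(\cdot,u)],$$
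$$R(\psi)=H_0(\psi)+\frac12\sum_{k\ge1}\int\psi\Big(|\nabla[V_k(\cdot,u)]|^2+\nabla u\cdot\nabla[((DV_k)V_k)(\cdot,u)]\Big).$$
The chain rule gives (2.5). ∎

Set
$$\Lambda_T^\varepsilon=1+\sup_{t\le T}E(t)+\int_0^T\!\!\int|\tau_\varepsilon|^2.$$
Taking $\psi=1$ and using the Burkholder–Davis–Gundy (BDG) and Gronwall inequalities, we obtain
$$\mathbb E(\Lambda_T^\varepsilon)^p\le C_{p,T}(1+\|\nabla u_0\|_{L^2}^2)^p. \tag{2.6}$$

## 3. Pathwise estimates at all centres and scales

Fix a smooth function $q$ on $M\times M$ that equals $\operatorname{dist}^2$ where $\operatorname{dist}\le2r_M$ and is at least $4r_M^2$ elsewhere. Then $q$ is comparable to $\operatorname{dist}^2$, and in the second variable
$$|\nabla^2q-2g|\le Cq,\qquad\big||\nabla q|^2-4q\big|\le Cq^2. \tag{3.1}$$
For $z_0=(x_0,t_0)$ and $t<t_0$, put $\sigma=t_0-t$ and
$$\Phi_{z_0}(t)=\sigma^{1-d/2}\int_M\exp\Big(-\frac{q(x_0,x)}{4\sigma}\Big)e(x,t)\,\mathrm dx.$$

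**Proposition 3.1.** *For $T\in\mathbb N$ there are random variables $\ell=\ell_T^\varepsilon\in(0,1]$, with $\sup_\varepsilon\mathbb E\,\ell^{-1}<\infty$, such that almost surely the following hold.*

*(a) For all $z=(x,t)$ and $r\le r_M$ with $r^2\le t\le T$ and $2r^2<\ell$,*
$$r^{2-d}\Big(\sup_{t-r^2/4\le s\le t}\int_{B_{r/2}(x)}e(s)+\int_{P_{r/2}(z)}|\tau_\varepsilon|^2\Big)\le C\Big(r^{-d}\int_{t-r^2}^t\int_{B_{9r/10}(x)}e+\Lambda_T^\varepsilon r^{3/2}\Big).$$

*(b) If $J=0$, then for all $x_0\in M$ and $0\le s<t<t_0\le T$ with $t_0-s<\ell$,*
$$\Phi_{z_0}(t)\le C\big(\Phi_{z_0}(s)+\Lambda_T^\varepsilon(t_0-s)^{3/4}\big).$$

*Proof.* For (a), let $\Gamma=\zeta^2$, where $0\le\zeta\le1$ is smooth, equals $1$ on $[0,\frac14]$ and vanishes on $[\frac13,\infty)$. For (b), let $\Gamma(w)=\exp(-w/4)$. For $z_0\in M\times[0,T+1]$ and times $t\ge0$ with $0<\sigma\le1$, define
$$\psi=\sigma^{1-d/2}\,\Gamma\big(q(x_0,\cdot)/\sigma\big),\qquad Y_{z_0}(t)=\int\psi e+\sigma^{3/4}(1+E).$$
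Since $\int\psi\le C\sigma$, Lemma 2.1 gives
$$\mathrm dY_{z_0}=b_{z_0}\,\mathrm dt+Y_{z_0}\,\mathrm d\mathfrak m_{z_0},\qquad b_{z_0}\le\mathcal D(\psi)+CY_{z_0},$$
where
$$\mathfrak m_{z_0}(t)=\sum_{k\ge1}\int_0^t\gamma_k(z_0,s)\,\mathrm dW^k_s,\qquad\gamma_k=\frac{H_k(\psi+\sigma^{3/4})}{Y_{z_0}},\qquad\|\gamma\|_{\ell^2}\le C.$$
We set $\gamma=0$ when $\sigma\notin(0,1]$.

*Step 1: a common modulus of continuity for the martingales.* For $0<\sigma<1$ we have $|\nabla_{z_0}(\psi+\sigma^{3/4})|\le C\sigma^{-d/2}$ and $Y_{z_0}\ge\sigma^{3/4}(1+E)$. By (2.5) and the quotient rule,
$$\|\nabla_{z_0}\gamma\|_{\ell^2}\le C\sigma^{-d/2-3/4}\le C\sigma^{-d}.$$
This bound is deterministic and independent of $\varepsilon$.

Let $z_0,z_0'$ have distance $h\le1$ in the product metric, and put $\lambda=h^{1/(2d)}$. Outside a set of times of measure at most $5\lambda$, either both integrands vanish or both values of $\sigma$ lie in $(\lambda,1)$. In the second case the integrands differ by at most $Ch\lambda^{-d}=Ch^{1/2}$. Therefore
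$$\int_0^\infty\|\gamma(z_0,s)-\gamma(z_0',s)\|_{\ell^2}^2\,\mathrm ds\le Ch^{1/(2d)}.$$
By BDG, for every finite $p$,
$$\|\mathfrak m_{z_0}(t)-\mathfrak m_{z_0'}(t')\|_{L^p(\Omega)}\le C_p\big(h^{1/(4d)}+|t-t'|^{1/2}\big).$$
Kolmogorov's continuity theorem, applied in the variables $(z_0,t)$, gives a version such that
$$|\mathfrak m_{z_0}(t)-\mathfrak m_{z_0}(s)|\le K|t-s|^{1/(8d)}\quad\text{for all }z_0,s,t,\qquad\mathbb EK^p\le C_{p,T}.$$
Put $Z_{z_0}=\exp(-\mathfrak m_{z_0}+\frac12\langle\mathfrak m_{z_0}\rangle)$ and $\ell=c(1+K)^{-8d}$, using the larger $K$ of the two profiles $\Gamma$. For small $c$,
$$\tfrac12\le Z_{z_0}(t)/Z_{z_0}(s)\le2\qquad\text{whenever }|t-s|\le\ell.$$

*Step 2: removal of the martingale.* For fixed $z_0$, Itô's formula gives $\mathrm d(Y_{z_0}Z_{z_0})=Z_{z_0}b_{z_0}\,\mathrm dt$. Suppose that $b_{z_0}\le\alpha Y_{z_0}+\Xi_1-\Xi_2$ with $\alpha,\Xi_1,\Xi_2\ge0$. Multiplying by $\exp(-\int_s^\cdot\alpha)$ and integrating, we find for $t_0-\ell<s<t<t_0$, $s\ge0$, that
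$$Y_{z_0}(t)+\int_s^t\Xi_2\le4\exp\Big(\int_s^t\alpha\Big)\Big(Y_{z_0}(s)+\int_s^t\Xi_1\Big). \tag{3.2}$$
Both sides of (a) and (b) are continuous in their parameters. It therefore suffices to use (3.2) for a countable dense set of centres $z_0$.

*Step 3: proof of (a).* We have $|\partial_t\psi|+|\nabla\psi|^2/\psi\le C\sigma^{-d/2}1_{\{q\le\sigma/3\}}$. By Young's inequality, (3.2) applies with
$$\alpha=C,\qquad\Xi_1=C\sigma^{-d/2}\int_{\{q\le\sigma/3\}}e,\qquad\Xi_2=\tfrac12\int\psi|\tau_\varepsilon|^2.$$
Take $z_0=(x,t+r^2)$. On $[t-r^2,t]$ we have $r^2\le\sigma\le2r^2$, so
$$c\,r^{2-d}1_{B_{r/2}(x)}\le\psi\le r^{2-d}1_{\{q\le\sigma/3\}},\qquad\{q\le\sigma/3\}\subset B_{9r/10}(x).$$
Averaging (3.2) over initial times in $(t-r^2,t-r^2/4)$ proves (a).

*Step 4: proof of (b).* Now $A_\varepsilon=I$. By (2.3),
$$\int\tau_\varepsilon\cdot\nabla_{\nabla\psi}u=\int\big(e\Delta\psi-\nabla^2\psi(\nabla u,\nabla u)\big).$$
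Also $-\psi|\tau_\varepsilon|^2-2\tau_\varepsilon\cdot\nabla_{\nabla\psi}u\le|\nabla_{\nabla\psi}u|^2/\psi$. Together these give
$$\mathcal D(\psi)\le\int\big(e(\partial_t+\Delta)\psi-\psi\,\nabla^2\log\psi(\nabla u,\nabla u)\big).$$
With $w=q/\sigma$, (3.1) yields
$$\frac{(\partial_t+\Delta)\psi}{\psi}\le-\frac1\sigma+C(w+w^2),\qquad-\nabla^2\log\psi(\nabla u,\nabla u)\le\Big(\frac1\sigma+Cw\Big)e.$$
Hence $\mathcal D(\psi)\le C\int(w+w^2)\psi e$.

Where $w\le\sigma^{-1/4}$ we have $w+w^2\le2\sigma^{-1/2}$. Elsewhere $(w+w^2)\psi\le C$. Thus
$$\mathcal D(\psi)\le C\sigma^{-1/2}\Phi_{z_0}+CE\le C\sigma^{-3/4}Y_{z_0}.$$
Apply (3.2) with $\Xi_1=\Xi_2=0$ and the integrable function $\alpha=C\sigma^{-3/4}$. ∎

## 4. Two estimates on a time slice

In this section $u:M\to\mathbb R^L$ is any smooth map, $\varepsilon>0$ is arbitrary, and $\rho\le r_M$. We use the standard pointwise inequality
$$|w(x)|\le Cs\,\mathcal M(|\nabla w|)(x)+\frac1{|B_s|}\int_{B_s(x)}|w|\qquad(s>0) \tag{4.1}$$
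on $\mathbb R^d$, where $\mathcal M$ is the Hardy–Littlewood maximal operator.

**Lemma 4.1.** *There is $\eta_1>0$ with the following property. If $s^{2-d}\int_{B_s(y)}e\le\eta_1$ for all $y\in B_\rho(x)$ and $s\le\rho$, then*
$$\int_{B_{\rho/2}(x)}\big(|\nabla^2u|^2+|f|^2+e^2\big)\le C\int_{B_\rho(x)}\big(|\tau_\varepsilon|^2+\rho^{-2}e\big).$$

*Proof.* Rescale to $\rho=1$ and put $G=|\nabla^2u|^2+|f|^2$. Let $\frac12\le s_1<s_2\le1$ and $\bar s=(s_1+s_2)/2$. For any cutoff $\zeta$,
$$\int\zeta^2|\tau_\varepsilon|^2=\int\zeta^2\big(|\Delta u|^2+|f|^2+2\varepsilon^{-2}D^2F(u)(\nabla u,\nabla u)\big)+4\int\zeta f\cdot\nabla_{\nabla\zeta}u.$$
By (2.2), $\varepsilon^{-2}D^2F(u)(\nabla u,\nabla u)\ge-C|f|e-Ce^2$. Integration by parts also gives
$$\int\zeta^2|\nabla^2u|^2\le C\int\zeta^2|\Delta u|^2+C\int(\zeta^2+|\nabla\zeta|^2)|\nabla u|^2.$$
Young's inequality therefore yields
$$\int_{B_{s_1}}G\le C\int_{B_{\bar s}}\big(|\tau_\varepsilon|^2+e^2+(s_2-s_1)^{-2}e\big). \tag{4.2}$$

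Next let $w=\zeta\sqrt e$, where now $\zeta$ equals $1$ on $B_{\bar s}$ and is supported in $B_{s_2}$. View $w$ as a function on $\mathbb R^d$ through normal coordinates. By hypothesis, its average over a ball of any radius $s$ centred in $B_1$ is at most $C\sqrt{\eta_1}/s$. Optimising $s$ in (4.1) gives $w^4\le C\eta_1(\mathcal M|\nabla w|)^2$. Since $|\nabla\sqrt e|\le|\nabla^2u|+|f|$, the maximal theorem gives
$$\int_{B_{\bar s}}e^2\le C\eta_1\int_{B_{s_2}}\big(G+(s_2-s_1)^{-2}e\big). \tag{4.3}$$
For small $\eta_1$, (4.2) and (4.3) imply
$$\int_{B_{s_1}}G\le\frac12\int_{B_{s_2}}G+\frac{C}{(s_2-s_1)^2}\int_{B_1}(|\tau_\varepsilon|^2+e).$$
Iterating this over a geometric sequence of radii [10, Ch. V, Lemma 3.1] gives $\int_{B_{3/4}}G\le C\int_{B_1}(|\tau_\varepsilon|^2+e)$. Then (4.3) bounds $\int_{B_{1/2}}e^2$. ∎

**Lemma 4.2.** *If $d\le4$, then for $0<s\le\rho$,*
$$s^{2-d}\int_{B_s(y)}e\le C\rho^{2-d}\int_{B_\rho(y)}e+C\rho^{4-d}\int_{B_\rho(y)}|\tau_\varepsilon|^2.$$

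*Proof.* The case $d=2$ is trivial, so let $d\in\{3,4\}$. Put $\varrho=\operatorname{dist}(\cdot,y)$ and $\mathcal E(s)=s^{2-d}\int_{B_s}e$. Integrate (2.3) against $\varrho\nabla\varrho$ over $B_s$. Since $\nabla(\varrho\nabla\varrho)=g+O(\varrho^2)$ and $\operatorname{tr}S\ge(d-2)e$,
$$\mathcal E'(s)+Cs\,\mathcal E(s)\ge s^{2-d}\int_{\partial B_s}|\partial_\varrho u|^2-s^{1-d}\int_{B_s}\varrho\,|\tau_\varepsilon||\partial_\varrho u|.$$
Multiply by the bounded integrating factor and integrate from $s$ to $\rho$. With $\varrho_s=\max(\varrho,s)$,
$$\mathcal E(s)+\int_{B_\rho\setminus B_s}\varrho^{2-d}|\partial_\varrho u|^2\le C\mathcal E(\rho)+C\int_{B_\rho}\varrho_s^{3-d}|\tau_\varepsilon||\partial_\varrho u|.$$
The last term is at most
$$\frac14\int_{B_\rho}\varrho_s^{2-d}|\partial_\varrho u|^2+C\int_{B_\rho}\varrho_s^{4-d}|\tau_\varepsilon|^2.$$
Absorb the first summand on the left, and use $\varrho_s^{4-d}\le\rho^{4-d}$ in the second. ∎

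## 5. The limit process

Put $U^\varepsilon(t)=\int_0^t\tau_\varepsilon\,\mathrm ds$. The noise coefficients are bounded. Hence (2.6), BDG and Kolmogorov's theorem show that $u^\varepsilon$ is bounded in probability in $L^\infty(0,T;H^1)\cap C^{1/3}([0,T];L^2)$. Likewise $U^\varepsilon$ is bounded in probability in $H^1(0,T;L^2)$. The variables
$$\big(u^\varepsilon,\;U^\varepsilon,\;(W^k)_k,\;(\Lambda_T^\varepsilon,1/\ell_T^\varepsilon)_{T\in\mathbb N}\big)$$
are therefore tight in the Polish space
$$C([0,\infty);L^2)\times C([0,\infty);H^{-1})\times C([0,\infty))^{\mathbb N}\times(\mathbb R^2)^{\mathbb N}.$$

By Skorokhod's theorem, along a sequence $\varepsilon_n\to0$ there are copies that converge almost surely. Call the limit $(u,U,W,(\Lambda_T,1/\ell_T)_T)$, and write $u_n,e_n,\tau_n$ for the approximating quantities. Equation (2.4) and Proposition 3.1 are properties of the joint law, so they hold for the copies. Fatou's lemma and (2.6) give the stated moments of $\Lambda_T$.

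Almost surely, $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t$. Moreover $u(t)$ is $N$-valued, because $\int F(u_n(t))\to0$. We also have $\tau_n\rightharpoonup\bar\tau:=\partial_tU$ in $L^2(M\times(0,T))$. Since $\bar u_n\to u$ in $L^2(M\times(0,T))$, it follows that $A_{\varepsilon_n}\tau_n\rightharpoonup(I+J(u))\bar\tau$.

Independence of future increments from the past is preserved in the limit. Thus the $W^k$ are independent Brownian motions for the augmented filtration generated by $(u,U,W)$. Stochastic integrals converge in probability when the Wiener processes converge uniformly and the integrands converge in $L^2_t$ in Hilbert–Schmidt norm [6, Lemma 2.1]. Hence, with $X$ given by (1.2),
$$u(t)=u_0+\int_0^tb\,\mathrm ds+X_t,\qquad b=(I+J(u))\bar\tau. \tag{5.1}$$
It remains to prove that $\bar\tau=\tau(u)$ and that $u$ is partially regular.

First, $\bar\tau$ is tangent to $N$. On $N$ we have $D\Pi\,V_k=V_k$, and hence $D^2\Pi(V_k,V_k)+D\Pi\,(DV_k)V_k=(DV_k)V_k$. Apply Itô's formula to $\Pi(u(x,\cdot))=u(x,\cdot)$, for almost every $x$, and compare with (5.1). This gives $D\Pi(u)b=b$. The range of $J(u)$ is tangent, so $\bar\tau=b-J(u)\bar\tau$ is tangent.

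Next, BDG and Kolmogorov's theorem give $X\in C^\alpha([0,T];L^p(M))$ almost surely, for all $\alpha<1/2$ and $p<\infty$. Choose $2\alpha-d/p>9/10$. By Hölder's inequality, for all $r$ below a positive random threshold,
$$r^{-d/2}\|X_t-X_s\|_{L^2(B_r(x))}\le r^{9/10}\qquad(x\in M,\ s,t\le T,\ |t-s|\le r^2). \tag{5.2}$$

**From now on we fix $T$ and a sample point outside a null set, and write $\Lambda=\Lambda_T\ge1$.** Along a further subsequence, which may depend on the sample point,
$$e_n\,\mathrm dx\,\mathrm dt\rightharpoonup\mu,\qquad D^2\Pi(u_n)(\nabla u_n,\nabla u_n)\,\mathrm dx\,\mathrm dt\rightharpoonup\nu$$
as measures on $M\times[0,T]$. This extraction changes neither $u$ nor $\bar\tau$. We have $|\nu|\le C\mu$ and $\mu(M\times[s,t])\le\Lambda(t-s)$.

By the second identity in (2.1),
$$\Delta\Pi(u_n)=D\Pi(u_n)\tau_n+D^2\Pi(u_n)(\nabla u_n,\nabla u_n).$$
Passing to the limit and using the tangency of $\bar\tau$, we obtain
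$$\Delta u=\bar\tau+\nu. \tag{5.3}$$

Choose $r_*\in(0,r_M]$ such that $6r_*^2<\ell_T$ and (5.2) holds for $r\le r_*$. For $z=(x,t)$ and $r\le r_*$ with $r^2\le t\le T$, define
$$a(z,r)=r^{-d}\mu(P_r(z))+\Lambda r^{3/2}.$$
For each such $(z,r)$, Proposition 3.1(a) gives, for all large $n$,
$$\sup_{t-r^2/4\le s\le t}\int_{B_{r/2}(x)}e_n(s)+\int_{P_{r/2}(z)}|\tau_n|^2\le Cr^{d-2}a(z,r). \tag{5.4}$$
By lower semicontinuity, (5.4) also holds with $\frac12|\nabla u|^2$ and $\bar\tau$ in place of $e_n$ and $\tau_n$.

## 6. Energy decay

Given $(z,r)$ as above, call $s\in(t-r^2/4,t)$ *good for $u_n$* if
$$\rho^{2-d}\int_{B_\rho(y)}e_n(s)\le\eta_1\qquad\text{for all }y\in B_{r/4}(x),\ \rho\le r/4.$$
Otherwise call it *bad*.

Suppose that $d\le4$ and that $a(z,r)$ is below a fixed small constant. By Lemma 4.2 and (5.4), for large $n$ every bad time satisfies $r^{4-d}\int_{B_{r/2}(x)}|\tau_n(s)|^2\ge c$. Chebyshev's inequality and (5.4) then give a deterministic constant $C_0$ for which the following holds.

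> **(S)** For all large $n$, the bad times have measure at most $C_0\,a(z,r)\,r^2$.

If $d>4$, we define property (S) with $C_0=1$. In case (A) it will follow from the monotonicity formula.

**Proposition 6.1.** *There are deterministic $\theta\in(0,\frac1{16})$ and $\eta_0\in(0,1)$ such that, if $a:=a(z,r)\le\eta_0$ and (S) holds, then*
$$a(z,\theta r)\le\theta^{5/4}a, \tag{6.1}$$
$$\limsup_n\int_{P_{r/16}(z)}|\nabla(u_n-u)|^2\le Ca^2r^d. \tag{6.2}$$

*Proof.* Use normal coordinates and rescale parabolically so that $P_r(z)$ becomes $P_1=B_1\times(-1,0)$. The rescaled metric differs from the Euclidean one by $O(r^2)$ in $C^1$. Let $\Delta_0$ be the Euclidean Laplacian. Note that $r^{3/2}\le a\le1$.

*Step 1: approximation by a linear system.* We claim that for each $\delta\in(0,\frac18)$, if $a$ is small enough in terms of $\delta$, there is a smooth map $h$ with
$$\|u-h\|_{L^2(P_{1/4})}\le C\delta\sqrt a,\qquad\sup_{P_{1/4}}\big(|\nabla h|+|\nabla^2h|\big)\le C\sqrt a. \tag{6.3}$$

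Put $\hat X_t=X_t-X_{-1/4}$ for $t\in[-\frac14,0]$. By (5.2), $\|\hat X_t\|_{L^2(B_{1/2})}\le Ca^{3/5}$. Let $y_0$ be the mean of $u(-\frac14)$ over $B_{1/2}$. Poincaré's inequality, (5.1) and (5.4) give
$$\sup_{-1/4\le t\le0}\|u(t)-y_0\|_{L^2(B_{1/2})}\le C\sqrt a.$$
With the constant matrix $A=I+J(y_0)$, equations (5.1) and (5.3) yield
$$\partial_t(u-\hat X)-A\Delta_0u=(J(u)-J(y_0))\bar\tau-A\nu+A(\Delta-\Delta_0)u\quad\text{in }P_{1/2}.$$
The first two terms on the right have total mass at most $Ca$ and absolutely continuous time marginals. The last has norm at most $Cr^2\sqrt a\le Ca$ in $L^2_tH^{-1}_x$.

Let $w$ be the spatial mollification of $u-\hat X$ at scale $\delta$. On $\mathcal O=B_{3/8}\times(-\frac14,0)$, the function $\Xi:=\partial_tw-A\Delta_0w$ is the mollification of the right-hand side above plus $A\Delta_0\hat X$. Hence
$$\|\Xi\|_{L^1_tL^2_x(\mathcal O)}\le C_\delta a^{3/5},\qquad\|w-u\|_{L^2(\mathcal O)}\le C\delta\sqrt a+Ca^{3/5}.$$

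Solve $\partial_tw'-A\Delta_0w'=1_{\mathcal O}\Xi$ on $\mathbb R^d$ with $w'(-\frac14)=0$. Because $A-I$ is skew, the semigroup is an $L^2$-contraction. So $\sup_t\|w'(t)\|_{L^2}\le C_\delta a^{3/5}$.

Then $h=w-w'$ solves $\partial_th=A\Delta_0h$ in $\mathcal O$. If $C_\delta a^{1/10}\le\delta$, it satisfies
$$\|u-h\|_{L^2(\mathcal O)}\le C\delta\sqrt a,\qquad\|h-y_0\|_{L^2(\mathcal O)}\le C\sqrt a.$$
Interior estimates for this constant-coefficient system prove (6.3).

*Step 2: decay.* Let $\mathcal G_n$ be the set of good times in $(-\frac1{16},0)$. By Lemma 4.1 and (5.4),
$$\int_{\mathcal G_n}\int_{B_{1/8}}\big(|\nabla^2u_n|^2+|f_n|^2+e_n^2\big)\le Ca. \tag{6.4}$$
By (2.2), the penalty part of $e_n$ is at most $C(\varepsilon_n/r)^2(|f_n|^2+e_n^2)$. Its integral over $B_{1/8}\times\mathcal G_n$ therefore tends to zero.

Apply the inequality $\|\nabla v\|_{L^2}^2\le C\|v\|_{L^2}(\|v\|_{L^2}+\|\nabla^2v\|_{L^2})$ on $B_{1/8}$ to $v=u_n-h$. By (6.3), (6.4) and the strong $L^2$ convergence of $u_n$,
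$$\limsup_n\int_{\mathcal G_n}\int_{B_{1/8}}|\nabla(u_n-h)|^2\le C\delta a.$$
By (S) and (5.4), the integral of $e_n$ over $B_{1/2}$ and the bad times is at most $Ca^2$. Also $\int_{P_\theta}|\nabla h|^2\le C\theta^{d+2}a$. Since $P_\theta$ is open,
$$\mu(P_\theta)\le\liminf_n\int_{P_\theta}e_n\le C(\theta^{d+2}+\delta+a)\,a.$$
Consequently
$$a(z,\theta r)\le\big(C\theta^2+\theta^{3/2}+C\theta^{-d}(\delta+a)\big)a.$$
Choose first $\theta$, then $\delta$, then $\eta_0$ small. This proves (6.1).

*Step 3: proof of (6.2).* Let $\zeta$ be a cutoff supported in $B_{1/8}$ and equal to $1$ on $B_{1/16}$. Then
$$\int\zeta^2|\nabla(u_n-u)|^2=-\int(u_n-u)\cdot\operatorname{div}(\zeta^2\nabla u_n)-\int\zeta^2\nabla u\cdot\nabla(u_n-u).$$
Integrate over $\mathcal G_n$. The first term tends to zero by (6.4). The second tends to zero by dominated convergence, since $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t$. The bad times again contribute at most $Ca^2$. ∎

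In case (B) we decrease $\eta_0$ so that $a(z,r)\le\eta_0$ implies (S).

## 7. Small energy implies regularity

For $z_0=(x_0,t_0)$ and $r\le r_*$ with $4r^2\le t_0\le T-4r^2$, define
$$\Theta(z_0,r)=r^{-d}\int_{M\times[t_0-4r^2,\,t_0+4r^2]}\exp\Big(-\frac{\operatorname{dist}(x,x_0)}r\Big)\mathrm d\mu+\Lambda r^{3/2}.$$

**Proposition 7.1.** *There is a deterministic $\eta_2>0$ with the following property. If $\Theta(z_0,r)\le\eta_2$, then on $Q_{r/4}(z_0)$ we have $\tau(u)=\bar\tau$, and all spatial derivatives of $u$ exist and are continuous.*

*Proof.* Write $Q=Q_r(z_0)$. For $z\in Q$ we have $a(z,r)\le C\eta_2$, which is at most $\eta_0$ if $\eta_2$ is small.

*Step 1: property (S) in case (A).* Let $y\in B_{2r}(x_0)$, $s\in(t_0-2r^2,t_0+r^2)$ and $\rho\le r$. Put $z'=(y,s+\rho^2)$. For $s'\in(t_0-4r^2,t_0-3r^2)$ we have $r^2<s+\rho^2-s'<6r^2$. For large $n$, Proposition 3.1(b) therefore gives
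$$\rho^{2-d}\int_{B_\rho(y)}e_n(s)\le C\Phi_{z'}(s)\le Cr^{2-d}\int_M\exp\Big(-\frac{\operatorname{dist}(x,x_0)}r\Big)e_n(s')+C\Lambda r^{3/2}.$$
Average over $s'$. The resulting bound does not depend on $y,s,\rho$, and its limit as $n\to\infty$ is at most $C\eta_2$. Choose $\eta_2$ so that $C\eta_2<\eta_1$. Then for large $n$ there are no bad times for any $z\in Q$ at any scale at most $r$.

*Step 2: Hölder continuity and the equation.* In both cases we may now iterate (6.1) at every $z\in Q$. In the rest of this proof, constants may depend on $r$ and on the sample point. We obtain
$$a(z,\rho)\le C\rho^{5/4}\qquad(z\in Q,\ \rho\le r).$$
By (5.4),
$$\int_{B_\rho(x)}|\nabla u(t)|^2\le C\rho^{d-3/4}\qquad((x,t)\in Q,\ \rho\le r/2). \tag{7.1}$$
Morrey's lemma bounds $u(t)$ locally in $C^{5/8}$, uniformly in $t$. Since $u\in C_tL^2_x$, it is continuous on $Q$.

For $\rho=\theta^jr$ with $j$ large, a given compact subset of $Q$ is covered by $C\rho^{-d-2}$ cylinders $P_{\rho/16}(z)$ with $z\in Q$. By (6.2), the upper limit of the integral of $|\nabla(u_n-u)|^2$ over that set is at most
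$$C\rho^{-d-2}\,\rho^{5/2}\,\rho^d=C\rho^{1/2}.$$
Letting $j\to\infty$ gives $\nabla u_n\to\nabla u$ in $L^2_{loc}(Q)$. Hence $\nu=D^2\pi(u)(\nabla u,\nabla u)$ on $Q$, and (5.3) gives $\tau(u)=\bar\tau$ there.

*Step 3: second derivatives.* For almost every $t$, let $u_1$ be the Dirichlet Green potential on $B_r(x_0)$ that solves
$$\Delta u_1=1_{B_{r/2}(x_0)}D^2\pi(u)(\nabla u,\nabla u).$$
The gradient of the Green function is $O(\operatorname{dist}^{1-d})$. By (7.1), the dyadic annulus of radius $2^{-j}$ about a point contributes $O(2^{-j/4})$ to $|\nabla u_1|$ at that point. Thus $u_1$ is Lipschitz, uniformly in $t$.

The map $u_2=u-u_1$ is bounded and solves $\Delta u_2=\bar\tau$ in $B_{r/2}(x_0)$. Interior $H^2$ estimates and the inequality $\|\nabla u_2\|_{L^4}^2\le C\|u_2\|_{L^\infty}\|u_2\|_{H^2}$ give
$$\int_{B_{r/3}(x_0)}|\nabla u(t)|^4\le C\big(1+\|\bar\tau(t)\|_{L^2}^2\big).$$
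So $\nabla u\in L^4(Q_{r/3}(z_0))$. The equation $\tau(u)=\bar\tau$ then gives $\nabla^2u\in L^2(Q_{r/4}(z_0))$.

*Step 4: removal of the noise.* Let $\varphi_t(x,y)$ solve
$$\mathrm d\varphi=\sum_{k\ge0}V_k(x,\varphi)\circ\mathrm dW^k,\qquad\varphi_0(x,y)=y.$$
By the theory of stochastic flows [13, §4.6], almost surely $(x,y)\mapsto(x,\varphi_t(x,y))$ is a smooth diffeomorphism of $M\times\mathbb R^L$ for every $t$. All derivatives of this map and of its inverse are continuous in $(x,y,t)$.

Define $v$ by $u(x,t)=\varphi_t(x,v(x,t))$. The Itô–Wentzell formula for the inverse flow [13, §§3.3, 4.4], applied to (5.1) for almost every $x$, gives
$$\partial_tv=D\varphi_t(x,v)^{-1}b.$$
By Fubini's theorem this identity holds almost surely on all of $M\times(0,\infty)$. Its exceptional null set therefore does not depend on $z_0$ or $r$.

By Steps 2 and 3, on $Q_{r/4}(z_0)$ the map $v$ is continuous and lies in $W^{2,1}_2$. By the chain rule it solves
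$$\partial_tv-\mathsf A(x,t,v)\Delta v=\mathsf B(x,t,v,\nabla v),\qquad\mathsf A=(D\varphi)^{-1}(I+J(\varphi))D\varphi. \tag{7.2}$$
Here $\mathsf B$ is a polynomial of degree at most two in $\nabla v$. All coefficients are smooth in $(x,v)$, with derivatives continuous in $(x,t,v)$.

Every eigenvalue of $\mathsf A$ has real part $1$. So (7.2) is a Petrovskii-parabolic system with continuous principal coefficients. We use the interior $L^p$ theory of such systems [18]: a $W^{2,1}_{2,loc}$ solution whose right-hand side lies in $L^p_{loc}$, $2\le p<\infty$, belongs to $W^{2,1}_{p,loc}$, with the corresponding local estimate.

*Step 5: bootstrap.* By (7.1), averages of $|\nabla v(t)|$ over balls of small radius $s$ are at most $Cs^{-1/2}$. Apply (4.1) to $\nabla v$ and optimise over small $s$. Locally this gives
$$|\nabla v|\le C\big(1+\mathcal M|\nabla^2v|\big)^{1/3},$$
where $\mathcal M$ is a local spatial maximal operator. Thus $\nabla^2v\in L^p_{loc}$ implies $\mathsf B\in L^{3p/2}_{loc}$, and hence $v\in W^{2,1}_{3p/2,loc}$.

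Starting from $p=2$, we get $v\in W^{2,1}_{p,loc}$ for every finite $p$. In particular $\nabla v$ is continuous. Taking spatial difference quotients in (7.2) and applying the same linear estimate shows inductively that every spatial derivative of $v$ lies in every $W^{2,1}_{p,loc}$. All these derivatives are therefore continuous. The same holds for $u=\varphi_t(x,v)$. ∎

## 8. Proof of the Theorem

Let $\Sigma'$ be the complement in $M\times(0,T)$ of the union of all cylinders $Q_{r/4}(z_0)$ with $\Theta(z_0,r)\le\eta_2$. It is relatively closed.

**The size of $\Sigma'$.** Fix $\kappa>0$. Let $r\le r_*$ be so small that $4r^2\le\kappa$ and $\Lambda r^{3/2}\le\eta_2/2$. Let $\mathcal I\subset[\kappa,T-\kappa]$ be an interval of length at most $r^2$. Choose a maximal family of points $z_i=(x_i,t_i)\in\Sigma'\cap(M\times\mathcal I)$, $1\le i\le m$, with the $x_i$ at mutual distance at least $r$.

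Each $z_i$ satisfies $\Theta(z_i,r)>\eta_2$. A ball of radius $jr$ contains at most $C(1+j)^d$ of the points $x_i$, so
$$\sum_i\exp\big(-\operatorname{dist}(x,x_i)/r\big)\le C\qquad\text{for all }x\in M.$$
All the time windows in the $\Theta(z_i,r)$ lie in one interval of length $9r^2$. Summing over $i$ gives $m\eta_2/2\le Cr^{-d}\cdot9r^2\Lambda$. By maximality,
$$\Sigma'\cap(M\times\mathcal I)\ \text{ is covered by at most }\ C\Lambda r^{2-d}\ \text{ sets }\ B_r(x_i)\times\mathcal I, \tag{8.1}$$
with $C$ deterministic.

Letting $r\to0$ in (8.1) bounds each time slice. To bound the whole set, cover $[\kappa,T-\kappa]$ by at most $Tr^{-2}+1$ such intervals, and let $r\to0$ and then $\kappa\to0$. We obtain
$$\mathcal H^{d-2}(\Sigma'_t)\le C\Lambda\quad(0<t<T),\qquad\mathcal P^d(\Sigma')\le CT\Lambda.$$

Define $\Sigma$ as the complement in $M\times(0,\infty)$ of the largest open set on which $u$ has continuous spatial derivatives of all orders. This set depends only on $u$. By Proposition 7.1, $\Sigma\cap\{t<T\}\subset\Sigma'$. This proves assertions 2 and 3.

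**The equation holds across $\Sigma'$.** Use Proposition 7.1 with countably many cylinders and test functions. For almost every $t\in(0,T)$, it gives
$$\int_M\Big(\nabla u\cdot\nabla\xi+\big(D^2\pi(u)(\nabla u,\nabla u)+\bar\tau\big)\cdot\xi\Big)=0 \tag{8.2}$$
for all Lipschitz $\xi$ with compact support in $M\setminus\Sigma'_t$.

Fix such a $t$ with $\bar\tau(t)\in L^2$. By (8.1), for small $r$ the $2r$-neighbourhood $O_r$ of $\Sigma'_t$ has volume at most $C\Lambda r^2$. Choose a Lipschitz function $0\le\zeta_r\le1$ that vanishes near $\Sigma'_t$, equals $1$ outside $O_r$, and satisfies $|\nabla\zeta_r|\le1/r$.

For arbitrary smooth $\xi$, insert $\zeta_r\xi$ in (8.2). The term containing $\nabla\zeta_r$ is bounded by
$$C\Lambda^{1/2}\|\xi\|_\infty\|\nabla u(t)\|_{L^2(O_r)},$$
which tends to zero as $r\to0$. The other terms converge by dominated convergence. So (8.2) holds for every smooth $\xi$. That is, $\tau(u(t))=\bar\tau(t)$ on $M$ for almost every $t<T$.

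This holds almost surely for every $T\in\mathbb N$. By (5.1), $u$ is a global weak martingale solution of (1.1). Assertion 1 follows from the definition of $\Lambda_T^\varepsilon$ and weak lower semicontinuity. ∎
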